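\documentclass[11pt]{amsart}

\usepackage{amscd,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{numberlesscorollary}{Corollary}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\diff}{\operatorname{diff}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hq}{/\!\!/}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{The Smale Conjecture for Connected Sums}
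\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K30, 57S05; Secondary 55P35, 58D05}

\maketitle

In this paper $M$ is a closed, connected, oriented smooth $3$-manifold, and
$\diff(M)$ is the identity component of its diffeomorphism group
$\Diff(M)$. A prime summand of $M$ is either $S^1\times S^2$ or an
irreducible manifold other than $S^3$, and an irreducible manifold is either
aspherical or elliptic. We call an elliptic manifold \emph{homogeneous} when
it is the quotient of the group of unit quaternions by a finite subgroup,
with either orientation. Examples are $\RP^3$, the lens spaces $L(m,1)$, and
the Poincar\'e sphere.

A.~Hatcher \cite{H83} confirmed Smale's conjecture that $\Diff(S^3)$ has the
homotopy type of its isometry group. S.~Hong, D.~McCullough and
J.~H.~Rubinstein \cite{HMR} proved the same for lens spaces other than
$\RP^3$, and used it to sort their diffeomorphism groups into homeomorphism
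types. After the work of many people, ending with that of R.~Bamler and
B.~Kleiner, it is known that for every irreducible $M$ the group $\diff(M)$
contains a compact Lie subgroup whose inclusion is a homotopy equivalence
(theorem~\ref{thm:irreducible} below). We say that $M$ \emph{satisfies the
Smale Conjecture} when it has this property.

Much less is known for reducible manifolds. Hatcher \cite{H81} treated
$S^1\times S^2$ and sums of two irreducible manifolds, and Z.~Lelkes
\cite{Lelkes} computed the rational cohomology of $B\!\Diff(M)$ for sums of
two generic lens spaces. A program of C\'esar de S\'a and Rourke \cite{CR}
and Hendriks and Laudenbach \cite{HL} relates $\Diff(M)$ to the groups of the
summands. It has recently been carried out for classifying spaces by R.~Boyd,
C.~Bregman and J.~Steinebrunner \cite{BBS1,BBS2}, who also described
$B\!\diff(P\#S^1\times S^2)$ for irreducible $P$. With three or more
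summands, the main calculation in the literature is that of J.~Kalliongis and
McCullough \cite{KM}, which produces infinitely many independent elements of
$\pi_1(\Diff(M))$.

Our first result finds all the manifolds that satisfy the Smale Conjecture.

\begin{theoremA}
The following are equivalent.
\begin{enumerate}
\item $M$ satisfies the Smale Conjecture.
\item $\diff(M)$ has the homotopy type of a finite complex.
\item $\pi_2(\Diff(M))=0$.
\item $M$ is irreducible, or $M=P\#\RP^3$ with $P$ aspherical or homogeneous,
or $M=\RP^3\#\RP^3\#\RP^3$.
\end{enumerate}
\end{theoremA}

The compact groups for the reducible manifolds in this list are shown in
Table~\ref{tab:compact}.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l}
$M$ & $\diff(M)$, up to homotopy\\
\hline
$\RP^3\#\RP^3$ & $\SO(3)$\\
$L(m,1)\#\RP^3$, $m>2$ & $\SO(2)$\\
$P\#\RP^3$, $P$ homogeneous, $\pi_1(P)$ noncyclic & trivial\\
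$P\#\RP^3$, $P$ aspherical & trivial\\
$\RP^3\#\RP^3\#\RP^3$ & $\SO(2)$
\end{tabular}
\medskip
\caption{Reducible manifolds that satisfy the Smale Conjecture}
\label{tab:compact}
\end{table}

For most other manifolds the place of the compact group is taken by a single
space, the loop space of a countably infinite wedge of $2$-spheres:
\[\U=\Omega\big(S^2\vee S^2\vee\cdots\big)\ .\]

\begin{theoremB}
Suppose that $M$ has at least three prime summands and is not
$\RP^3\#\RP^3\#\RP^3$, or that $M=N\#S^1\times S^2$ with $\pi_1(N)$ infinite.
Then $\diff(M)\simeq\U\times F$ for some space $F$.
\end{theoremB}

\begin{theoremC}
Suppose that $M$ has exactly three prime summands, all irreducible, or that
$M=(S^1\times S^2)\#(S^1\times S^2)$. Then $\diff(M)\simeq\U$, with one
exception: $\diff(\RP^3\#\RP^3\#\RP^3)\simeq\SO(2)$.
\end{theoremC}

So the homotopy type does not depend on the three summands. It is the same
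for three lens spaces as for three hyperbolic manifolds. The homotopy groups
can be read off at once.

\begin{numberlesscorollary}
Let $M$ be as in Theorem~B, and let $k\geq1$. Then $\pi_k(\Diff(M))$ has
\[\bigoplus_{m\geq2}\ \bigoplus_{i=1}^{\infty}\ \pi_{k+1}(S^m)\]
as a direct summand, and is isomorphic to this group if $M$ is also as in
Theorem~C. In particular $\pi_k(\Diff(M))$ has infinite rank for every
$k\geq1$, and $\diff(M)$ has the rational homotopy type of\/ $\U$.
\end{numberlesscorollary}

For $k=1$ the infinite rank is the theorem of \cite{KM}. That theorem is
usually quoted, for instance in \cite{BBS2}, for all manifolds with at least
three summands. Theorem~C shows that $\RP^3\#\RP^3\#\RP^3$ has to be excepted.

As in \cite{HMR}, the homotopy type gives the homeomorphism type. We write
$\R^\infty$ for the countable product of lines.

\begin{numberlesscorollary}
The group $\Diff(\RP^3\#\RP^3\#\RP^3)$ is homeomorphic to
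$S^1\times\Z\times\R^\infty$. The diffeomorphism groups of all the other
manifolds in Theorem~C are homeomorphic to one another.
\end{numberlesscorollary}

Theorem~A covers every $M$, and Theorem~B gives the rational homotopy type of
$\diff(M)$ for every $M$ with three or more summands that is not already in
Table~\ref{tab:compact}. Our integral results fall short of this generality.
We do not determine the factor $F$ when there are four or more summands, or
three summands that include an $S^1\times S^2$. In section~\ref{sec:rest} we
reduce that problem to a question about the suspension of $\diff(M)$.

\section{Outline of the proof}
\label{sec:outline}

Section~\ref{sec:reductions} collects what we need about irreducible
manifolds, and states the theorem of \cite{BBS1} that the space of sphere
systems which cut $M$ into irreducible pieces is contractible.
Section~\ref{sec:wedges} recalls some classical facts about loop spaces. The
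proof then has three steps.

Step~1, in section~\ref{sec:sliding}, produces the factor $\U$. We take a
piece of $M$ that has two boundary spheres and infinite fundamental group,
and slide one boundary sphere around the lifts of the other. Families of this
kind go back to \cite{CR}, \cite{HL} and \cite{KM}. We detect all of them at
once by watching how a diffeomorphism moves one proper line in the universal
cover relative to infinitely many others. This gives an explicit retraction
from $\diff(M)$ to $\U$. Section~\ref{sec:two} then disposes of sums of two
irreducible manifolds, where Hatcher's theorem leaves only a short
calculation.

Step~2, in section~\ref{sec:adding}, compares the stabilizer of a sphere
system with the stabilizer of the system obtained by adding one sphere. The
added sphere encloses two boundary spheres of a piece, which we think of as
points $x$ and $y$ that are close together. If $y$ is allowed to pass through
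the other translates of $x$ in the universal cover, then being close together
is no longer a restriction up to homotopy. This yields a retraction whose
fiber is a wedge of spheres. For $\RP^3$ the fiber is contractible, which
accounts for the exception in Theorem~C. The appearance of an infinite wedge
of $2$-spheres from the orbit of a point was observed in \cite{BBS2} for
$P\#S^1\times S^2$.

Step~3, in sections~\ref{sec:trees} and~\ref{sec:three}, assembles these
retractions. For the manifolds of Theorem~C, the classifying space
$B\!\diff(M)$ is a tree of spaces, and each new vertex multiplies its loop
space by the loop space of a wedge of spheres. Arguments of this type are
familiar from the study of polyhedral products, see for example
\cite{Stanton}. Every sphere occurs infinitely often, so the factors that
depend on the summands are absorbed. The remaining deductions are made in
section~\ref{sec:rest}.

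\section{Reductions}
\label{sec:reductions}

The group $\Diff(M)$ is a separable manifold modeled on $\R^\infty$, and so
has the homotopy type of a countable CW-complex (see \cite{BP}, and the
discussion in \cite{HMR}). We may therefore work with weak equivalences
throughout. The Borel construction for an action of $G$ on $X$ is written
$X\hq G$.

For a compact oriented manifold $N$, possibly disconnected, let
$\D(N;A_1,\ldots,A_k)$ be the group of orientation-preserving diffeomorphisms
that carry each $A_i$, and each component of $\partial N$, to itself. We use
without comment that restriction maps between spaces of diffeomorphisms and
embeddings are locally trivial \cite{Palais}, and that
$\D(S^2)\simeq\SO(3)$ \cite{Smale}.

Hatcher's theorem \cite{H83} implies that the space of smooth balls in a
$3$-manifold that contain a given point in their interiors is contractible.
Suppose that $C$ is obtained from a closed manifold $P$ by removing the
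interiors of disjoint balls $B_i$ about points $x_1,\ldots,x_k$. Then both of
the maps
\begin{equation}
\label{eq:balls}
\D(C)\longleftarrow\D(P;B_1,\ldots,B_k)\longrightarrow\D(P;x_1,\ldots,x_k)
\end{equation}
are homotopy equivalences. Under them, the map $B\D(C)\to B\!\SO(3)^k$ given
by restriction to $\partial C$ corresponds to the map that classifies the
tangent spaces at the $x_i$.

\begin{lemma}
\label{lem:cutting}
Suppose that $M=C\cup R$, where $C$ and $R$ are compact submanifolds that
meet along their common boundary, a union of $k$ spheres. Let $H$ be the
group of orientation-preserving diffeomorphisms of $M$ that preserve $C$ and
each of these spheres. Then the square
\[\begin{CD}
BH @>>> B\D(R)\\
@VVV @VVV\\
B\D(C) @>>> B\!\SO(3)^k
\end{CD}\]
is homotopy cartesian, and its vertical maps have connected fibers. The same
is true if $H$ and $\D(C)$ are replaced by the stabilizers of a sphere in the
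interior of $C$.
\end{lemma}

\begin{proof}
The restriction maps from $\D(C)$ and $\D(R)$ to $\D(S^2)^k$ are fibrations,
and they are onto because $\D(S^2)$ is connected. By uniqueness of collars,
$H$ is homotopy equivalent to their fiber product. So both vertical maps have
as fiber the classifying space of the group of diffeomorphisms of $R$ that
fix $\partial R$. A sphere in the interior of $C$ does not affect this
argument.
\end{proof}

The next theorem combines geometrization with results of Hatcher
\cite{H76,H83}, Ivanov \cite{Ivanov}, Gabai \cite{Gabai}, Hong, Kalliongis,
McCullough and Rubinstein \cite{HMR,HKMR}, McCullough and Soma \cite{MS}, and
Bamler and Kleiner \cite{BK1,BK2,BK3}. An account of who proved which case is
in \cite[section~4.1]{BBS1}.

\begin{theorem}
\label{thm:irreducible}
Let $P$ be a closed oriented irreducible $3$-manifold.
\begin{enumerate}
\item If $\pi_1(P)$ is finite, then $P=S^3/\Gamma$ with $\Gamma\subset\SO(4)$,
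and $\Isom(P)\to\Diff(P)$ is a homotopy equivalence.
\item If $\pi_1(P)$ is infinite, then the universal cover of $P$ is $\R^3$,
and $\diff(P)$ contains a torus, possibly trivial, whose inclusion is a
homotopy equivalence and whose orbit maps are injective on fundamental
groups.
\end{enumerate}
\end{theorem}

For an irreducible $P\neq S^3$, let $Y(P)$ be the homotopy fiber of
$B\D(P;x)\to B\!\SO(3)$. Equivalently $Y(P)=\Fr(P)\hq\D(P)$, where $\Fr(P)$
is the bundle of oriented frames. Let $o(P)$ be the rank of $\pi_3(Y(P))$.

\begin{lemma}
\label{lem:Y}
The universal cover of $Y(P)$ is homotopy equivalent to a product of $o(P)$
spheres, each of dimension $2$ or $3$. Moreover,
\begin{enumerate}
\item $Y(\RP^3)$ is contractible,
\item $o(P)=1$ if $P$ is aspherical, or is homogeneous and not $\RP^3$, and
\item $o(P)=2$ in all other cases.
\end{enumerate}
\end{lemma}

\begin{proof}
If $P$ is aspherical, theorem~\ref{thm:irreducible}(2) and the evaluation
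fibration $\D(P)\to P$ show that $\D(P;x)$ has contractible components. The
fibration $\SO(3)\to Y(P)\to B\D(P;x)$ then shows that the universal cover of
$Y(P)$ is equivalent to $S^3$.

If $P=S^3/\Gamma$, its orthonormal frame bundle is $\Gamma\backslash\SO(4)$.
The orientation-preserving isometry group is $N/\Gamma$, where $N$ is the
normalizer of $\Gamma$, and it acts freely on the frames. So
$Y(P)\simeq N\backslash\SO(4)$, which is a point for $\RP^3$. Let $\Gamma_1$
and $\Gamma_2$ be the two projections of the preimage of $\Gamma$ in
$S^3\times S^3$. The identity component of the preimage of $N$ is
$K_1\times K_2$, where $K_i$ is the identity component of the centralizer of
$\Gamma_i$. Thus $K_i$ is $S^3$ if $\Gamma_i=\{\pm1\}$, a circle if $\Gamma_i$
is a larger cyclic group, and trivial otherwise. The universal cover of
$Y(P)$ is $K_1\backslash S^3\times K_2\backslash S^3$. One of the $\Gamma_i$
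is $\{\pm1\}$ exactly when $\Gamma$ acts by left or right multiplications,
and both are $\{\pm1\}$ exactly when $P=\RP^3$.
\end{proof}

A \emph{system} in $M$ is a finite union $\Sigma$ of disjoint spheres, none
bounding a ball and no two parallel, such that each piece of $M$ cut along
$\Sigma$ becomes irreducible when its boundary is capped with balls. Here
$S^3$ counts as irreducible. The systems form a subspace of the space of
submanifolds of $M$, and they are partially ordered by inclusion. Our
reduction to configuration spaces rests on the following result of
\cite{BBS1}.

\begin{theorem}[Boyd--Bregman--Steinebrunner]
\label{thm:BBS}
If $M$ is reducible and is not $S^1\times S^2$, then the geometric
realization of the nerve of the topological poset of systems in $M$ is
contractible.
\end{theorem}

\section{Loop spaces of wedges of spheres}
\label{sec:wedges}

A \emph{wedge of spheres} will always be a countable wedge of spheres of
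dimension at least $2$, possibly a point. The \emph{weak product} of a
sequence of based spaces is the union of the finite partial products. Let
$\cP$ be the class of spaces homotopy equivalent to a finite or countable
weak product of copies of $S^1$ and of the spaces $\Omega S^m$, $m\geq2$. We
use four standard facts, for which see \cite[VII.2 and XI.6]{Whitehead} and
\cite{Gray}.

\begin{enumerate}
\item[(W1)] The suspension of a space in $\cP$ is a wedge of spheres. The
suspension of $\Omega S^2$ has one sphere in each dimension $\geq2$.
\item[(W2)] (Hilton--Milnor) If $W$ is a wedge of spheres, then
$\Omega W\in\cP$, and the factors of $\Omega W$ include one $\Omega S^m$ for
each $S^m$ in $W$. For $\U$, every $\Omega S^m$ with $m\geq2$ occurs
infinitely often, and there are no other factors.
\item[(W3)] If $F$ is a suspension, the homotopy fiber of the collapse
$A\vee F\to A$ is $F\vee(F\wedge\Omega A)$.
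\item[(W4)] A homotopy retract of a wedge of spheres is a wedge of spheres.
\end{enumerate}
For (W4), note that the retract is simply connected, and that its homology is
free and generated by spherical classes.

\begin{lemma}
\label{lem:absorb}
A weak product in $\cP$ in which every $\Omega S^m$, $m\geq2$, occurs
infinitely often is homotopy equivalent to $\U$.
\end{lemma}

\begin{proof}
By (W2), only the circle factors need attention. Since
$\Omega S^2\simeq S^1\times\Omega S^3$, a weak product of infinitely many
copies of $\Omega S^2$ is unchanged by countably many further circle factors.
\end{proof}

We also recall that if a connected space $A$ is a homotopy retract of a
connected topological group or loop space $G$, then $G\simeq A\times F$,
where $F$ is the homotopy fiber of the retraction. Indeed, multiplication
gives a map $A\times F\to G$ that is an isomorphism on homotopy groups.

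\section{Sliding and rotating spheres}
\label{sec:sliding}

\begin{proposition}
\label{prop:sliding}
Suppose that $M=N_1\#N\#N_2$ with $N_1,N_2\neq S^3$, or that
$M=N\#S^1\times S^2$. If $\pi_1(N)$ is infinite, then $\U$ is a homotopy
retract of $\diff(M)$.
\end{proposition}

\begin{proof}
In both cases $M$ contains a submanifold $C$ that is a copy of $N$ with two
open balls removed. Call its boundary spheres $S$ and $S'$, and put
$G=\pi_1(N)$. A component $\wt C$ of the preimage of $C$ in the universal
cover $\wt M$ is the universal cover of $C$. Its boundary spheres are the
translates $g\wt S$ and $g\wt S'$, $g\in G$, of chosen lifts. Each of them is
the frontier of its own component of $\wt M-\wt C$, which we call the region
\emph{behind} it. These regions are noncompact, since each contains another
copy of $\wt C$.

Let $Z$ be $C$ with a ball $B$ attached along $S'$. Its universal cover
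$\wt Z$ is $\wt C$ with balls $g\wt B$ attached along the $g\wt S'$. Let $b$
be the center of $\wt B$, and let $W$ be the wedge of $2$-spheres $S^2_i$,
$i\geq1$.

\vspace*{0.5ex}\noindent\textsl{A map from $\wt M$ to $W$.}
Choose $h\neq1$ in $G$ and a properly embedded arc $\beta$ in $\wt C$ from
$\wt S$ to $h\wt S$. Since $G$ is infinite and acts properly, there are
elements $g_1,g_2,\ldots$ for which the compact sets
$g_i(\wt S\cup\beta\cup h\wt S)$ are disjoint from one another and from
$\wt S$. Extend each arc $g_i\beta$ to a properly embedded line $\lambda_i$
in $\wt M$, using rays in the regions behind its two end spheres. The
$\lambda_i$ are disjoint and form a locally finite family. The
Pontryagin--Thom construction on thin tubes around them gives a map
$\rho\colon\wt M\to W$, which sends the normal disks of $\lambda_i$ to
$S^2_i$ and everything outside the tubes to the base point.

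The map $\rho$ is constant on and behind $\wt S$, and on and behind every
$g\wt S'$. In particular its restriction to $\wt C$ extends to a map
$\rho_Z\colon\wt Z\to W$ that is constant on the balls $g\wt B$. The sphere
$g_i\wt S$ meets $\lambda_i$ once and misses the other lines. Choose a map
$\sigma\colon W\to\wt Z$, based at $b$, whose restriction to $S_i^2$
represents the homology class of $g_i\wt S$. Then $\rho_Z\sigma$ is an
isomorphism on homology, so it is a homotopy equivalence.

\vspace*{0.5ex}\noindent\textsl{A map from $\diff(M)$ to $\Omega W$.}
The group $\pi_1(M)$ is a nontrivial free product, so has trivial center.
Each $\varphi\in\diff(M)$ therefore has a unique lift $\wt\varphi$ that
commutes with the covering transformations. This lift depends continuously on
$\varphi$. It moves points a bounded distance, and the bound is locally
uniform in $\varphi$.

Choose a proper map $\ell\colon\R\to\wt M$ that comes in from infinity behind
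$\wt S$, crosses $\wt C$ along an arc $\delta$, and goes out to infinity
behind $\wt S'$. For large $|t|$, the point $\wt\varphi(\ell(t))$ is still
behind $\wt S$ or $\wt S'$, so $\rho$ sends it to the base point. Thus
$r(\varphi)=\rho\circ\wt\varphi\circ\ell$ is a based loop in $W$,
parameterized by $[-\infty,\infty]$, and $r\colon\diff(M)\to\Omega W$ is
continuous.

\vspace*{0.5ex}\noindent\textsl{A map from $\Omega W$ to $\diff(M)$.}
Since $Z$ is parallelizable, the composite of $\sigma$ with $\wt Z\to Z$
lifts to a map $e$ from $W$ to the space of embeddings of $B$ in the interior
of $Z$, taking the base point to the inclusion. By isotopy extension there
are diffeomorphisms $\Phi_{w,t}$ of $Z$, depending continuously on
$w\in\Omega W$ and $t\in[0,1]$, such that $\Phi_{w,0}$ is the identity,
$\Phi_{w,t}$ is the identity near $\partial Z$, and $\Phi_{w,t}$ restricts to
$e(w(t))$ on $B$. We may take them to be the identity when $w$ is constant.
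The diffeomorphism $\Phi_{w,1}$ is the identity on $B$, so its restriction to
$C$ extends by the identity to a diffeomorphism $s(w)$ of $M$. Since
$\Omega W$ is connected, $s(w)\in\diff(M)$.

\vspace*{0.5ex}\noindent\textsl{The composite.}
Lift $\Phi_{w,t}$ to an isotopy $\wt\Phi_{w,t}$ of $\wt Z$ that starts at the
identity. It commutes with $G$, fixes $\partial\wt Z$, and moves $b$ along the
loop $\sigma w$. So $\wt\Phi_{w,1}$ is the identity on $\partial\wt C$, and the
preferred lift of $s(w)$ agrees with $\wt\Phi_{w,1}$ on $\wt C$ and preserves
each region behind a boundary sphere. Extend $\delta$ within $\wt B$ to a path
$\hat\delta$ that ends at $b$. Apart from constant portions, the loop
$r(s(w))$ is $\rho_Z\circ\wt\Phi_{w,1}\circ\hat\delta$. The square
$(t,u)\mapsto\wt\Phi_{w,t}(\hat\delta(u))$ gives a homotopy, continuous in
$w$, from the path $\wt\Phi_{w,1}\circ\hat\delta$ to the product of paths
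$\hat\delta\cdot\sigma w$. Therefore $rs$ is homotopic to
\[w\longmapsto(\rho_Z\hat\delta)\cdot(\rho_Z\sigma w)\ .\]
This is a homotopy equivalence of $\Omega W=\U$, since $\rho_Z\hat\delta$ is a
fixed loop and $\rho_Z\sigma$ is a homotopy equivalence.
\end{proof}

For manifolds with an $S^1\times S^2$ summand and little else, we use instead
the rotations that appear in \cite{H81}.

\begin{lemma}
\label{lem:rotating}
If $M$ contains a nonseparating sphere, then $\pi_2(\Diff(M))$ is infinite.
\end{lemma}

\begin{proof}
Identify a collar of the sphere with the shell $A=\{1\leq|v|\leq2\}$ in
$\R^3$. A smooth loop $w\colon[1,2]\to\SO(3)$ that equals the identity near
its ends defines a diffeomorphism $s(w)$ of $M$, supported in $A$, by
$s(w)(v)=w(|v|)v$.

Since $\pi_2(\SO(3))=0$, there is a framing of $M$ that is the Euclidean
framing on $A$. Let $\gamma$ be a closed curve that meets $A$ in a single
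radial segment $\{tv_0\mid1\leq t\leq2\}$. The derivative along $\gamma$,
measured in the framing, is a map from $\D(M)$ to the free loop space of
$\GL_3^+(\R)$. At $tv_0$, the derivative of $s(w)$ is
\[w(t)\big(I+t\,w(t)^{-1}w'(t)\,v_0v_0^T\big)\ .\]
The second factor is unipotent, because $w(t)^{-1}w'(t)$ is skew-symmetric, so
it can be deformed linearly to $I$. The composite of $s$ with the derivative
is thus homotopic to the inclusion of $\Omega\SO(3)$ in the free loop space.
This inclusion is injective on $\pi_2(\Omega\SO(3))\cong\Z$.
\end{proof}

\section{Two irreducible summands}
\label{sec:two}

\begin{proposition}
\label{prop:two}
Let $M=P_1\#P_2$, where the $P_i$ are irreducible and not $S^3$. If one
summand is $\RP^3$ and the other is aspherical or homogeneous, then $M$
satisfies the Smale Conjecture, with the group shown in
Table~\ref{tab:compact}. Otherwise $\pi_2(\Diff(M))$ is infinite.
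\end{proposition}

\begin{proof}
Write $M=Q_1\cup Q_2$, where $Q_i$ is $P_i$ with an open ball removed. Each
system in $M$ is a single sphere, so by theorem~\ref{thm:BBS} the space of
essential spheres is contractible, as was first proved in \cite{H81}. The
group $H=\D(M;Q_1)$ therefore has identity component homotopy equivalent to
$\diff(M)$. Lemma~\ref{lem:cutting} gives a fibration
\[Y(P_1)\times Y(P_2)\longrightarrow BH\longrightarrow B\!\SO(3)\ .\]
Since $\pi_4(B\!\SO(3))\cong\Z$, the rank of
$\pi_2(\Diff(M))\cong\pi_3(BH)$ is at least $o(P_1)+o(P_2)-1$. By
lemma~\ref{lem:Y}, this number is positive unless one summand, say $P_2$, is
$\RP^3$ and $P_1$ is aspherical or homogeneous.

In those cases $Y(P_2)$ is contractible, so the restriction
$H\to\D(Q_1)\simeq\D(P_1;x)$ is a homotopy equivalence. If $P_1$ is
aspherical, this group has contractible components. If $P_1$ is homogeneous,
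its orientation-preserving isometry group acts transitively, so by
theorem~\ref{thm:irreducible}(1), $\D(P_1;x)$ is equivalent to the isotropy
group of $x$. The identity component $K$ of the isotropy group is $\SO(3)$ for
$\RP^3$, a circle for $L(m,1)$ with $m>2$, and trivial when $\pi_1(P_1)$ is
noncyclic. Taking the removed ball to be round, $K$ acts on $Q_1$, and acts on
$\partial Q_1$ by rotations. The action extends over $Q_2$, because $\SO(3)$
acts on the complement of a round ball in $\RP^3$. The resulting inclusion
$K\to\diff(M)$ is a homotopy equivalence.
\end{proof}

\section{Adding a sphere}
\label{sec:adding}

Suppose that $M=C\cup R$ as in lemma~\ref{lem:cutting}, and that $C$ is
obtained from a closed irreducible manifold $P$ by removing $k$ open balls. We
assume that either
\begin{enumerate}
\item[(i)] $P\neq S^3$ and $k=2$, or
\item[(ii)] $P=S^3$ and $k=4$.
\end{enumerate}
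Let $S$ be a sphere in the interior of $C$ that bounds a ball $B$ in $P$
containing exactly two of the removed balls. Write $H'$ for the group of
lemma~\ref{lem:cutting}, and $H$ for the stabilizer of $S$ in $H'$.

\begin{proposition}
\label{prop:adding}
The map $BH\to BH'$ has the following properties.
\begin{enumerate}
\item It is injective on fundamental groups. In case (i) it is not surjective
on fundamental groups.
\item The induced map of universal covers has a left homotopy inverse, whose
homotopy fiber $F$ is a wedge of spheres.
\item If $P=\RP^3$, then $F$ is contractible. Otherwise $F$ contains a sphere
of every dimension $\geq2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $G=\pi_1(P)$. Let $\wt\D$ be the identity component of the group of lifts
of elements of $\D(P)$ to the universal cover $\wt P$. Being connected, it
commutes with $G$. We write a $k$-tuple of points of $\wt P$ as $(x,y,z)$,
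where $z$ is empty in case (i), and $z=(z_1,z_2)$ in case (ii). When
$\wt P=S^3$ we need an auxiliary point $x'$. In case (i) it is $g_0x$, for a
fixed $g_0\neq1$ in $G$, and in case (ii) it is $z_1$. Define three spaces on
which $\wt\D$ acts.
\begin{itemize}
\item $\cO$ consists of the tuples $(x,y,z)$ whose images in $P$ are distinct.
\item $\cO^-$ consists of the tuples $(\wt B,x,y,z)$, where $(x,y,z)\in\cO$,
and $\wt B$ is a ball in $\wt P$ that projects to an embedded ball in $P$,
contains $x$ and $y$ in its interior, and misses $z$.
\item $\cO^+$ consists of the tuples $(x,y,z)$ for which the points of $(x,z)$
are distinct, $y\neq x$, and, when $\wt P=S^3$, also $y\neq x'$.
\end{itemize}
The evident maps $\cO^-\to\cO\to\cO^+$ are equivariant, and they are maps of
fibrations over the space of tuples $(x,z)$.

We examine the fibers over $(x,z)$. The space of balls $\wt B$ is
contractible, so the fiber of $\cO^-$ is equivalent to a small sphere about
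$x$. The fiber of $\cO^+$ is $\R^3-\{x\}$ or $S^3-\{x,x'\}$, which is
equivalent to the same sphere. Hence $\cO^-\to\cO^+$ is a homotopy
equivalence.

The fiber of $\cO$ is the complement in $\wt P$ of the $G$-orbits of the
points of $(x,z)$. It is simply connected, and its reduced homology is free on
the small spheres about the deleted points, omitting $x'$ when $\wt P=S^3$. So
it is equivalent to $S^2\vee V$, where $S^2$ is the sphere about $x$ and $V$ is
the wedge of the others. Its map to the fiber of $\cO^+$ is the collapse of
$V$. By (W3), the homotopy fiber of $\cO\to\cO^+$ is
\[F=V\vee(V\wedge\Omega S^2)\ .\]
The number of spheres in $V$ is infinite if $G$ is infinite, is $|G|-2$ in case
(i) if $G$ is finite, and is $1$ in case (ii). By (W1), $F$ is a wedge of
spheres with the properties listed in (3).

Now form the Borel constructions $\cC^-\to\cC\to\cC^+$ for the actions of
$\wt\D$. The composite is again an equivalence, and the second map again has
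fiber $F$. The configuration space of $k$ points in $P$ is the quotient of
$\cO$ by $G^k$. Its Borel construction for $\D(P)$ is thus the Borel
construction of $\cO$ for the group of $k$-tuples of lifts of a common element
of $\D(P)$, and this group has identity component $\wt\D$. Using
\eqref{eq:balls}, we see that $\cC$ is a connected covering space of $B\D(C)$.

In the same way, $B\D(C;S)$ is the Borel construction for the action of
$\D(P)$ on the connected space of configurations together with a ball that
contains exactly the first two points. The covering space of $B\D(C;S)$ induced
by $\cC$ has one component for each $g\in G$, defined by the condition that
$y$ lie in $g\wt B$, where $\wt B$ is the lift of the ball that contains $x$.
The component for $g=1$ is $\cC^-$.

The map $\cC\to B\!\SO(3)^k$ classifies the tangent spaces of $\wt P$ at the
$k$ points. These tangent spaces are still defined when the points are allowed
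to coincide, so the map extends to $\cC^+$. Pull back the fibration
$B\D(R)\to B\!\SO(3)^k$ to our three spaces, obtaining connected spaces
\[E^-\longrightarrow E\longrightarrow E^+\ .\]
The composite is a homotopy equivalence, and the second map has fiber $F$.
Since $F$ is simply connected, both maps are isomorphisms on fundamental
groups. By lemma~\ref{lem:cutting}, $E$ is a covering space of $BH'$, and $E^-$
is one of the $|G|$ components of the induced covering space of $BH$.

The kernel of $\pi_1(BH)\to\pi_1(BH')$ lies in $\pi_1(E^-)$, which maps
isomorphically to $\pi_1(E)$, so the kernel is trivial. In case (i) the induced
covering space is disconnected, so the map is not surjective. This proves (1).
Passing to the universal covers of $E^-$, $E$ and $E^+$ proves (2) and (3).
\end{proof}

\section{Trees of spaces}
\label{sec:trees}

Consider a countable tree whose vertices are divided into \emph{small} and
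\emph{large} ones, with each edge joining a small vertex to a large one.
Suppose that we are given a simply connected space $X_u$ for each vertex $u$,
and a map $X_u\to X_v$ for each edge from a small vertex $u$ to a large vertex
$v$. The \emph{total space} $T$ is the homotopy colimit of this diagram, that
is, the union of the mapping cylinders.

\begin{proposition}
\label{prop:tree}
Suppose that the map of each edge $e$ has a left homotopy inverse whose
homotopy fiber $F_e$ is a wedge of spheres. Let $u_0$ be a small vertex with
$\Omega X_{u_0}\in\cP$. For a large vertex $v$, let $e(v)$ be the edge at $v$
that points toward $u_0$. Then $\Omega T$ is homotopy equivalent to the weak
product
\[\Omega X_{u_0}\times\prod_v\Omega W_v\ ,\]
taken over the large vertices, where $W_v$ is a wedge of spheres that contains
$F_{e(v)}$ as a wedge summand. If every $F_e$ is contractible, then
$X_{u_0}\to T$ is a homotopy equivalence.
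\end{proposition}

\begin{proof}
The last statement is clear, since the edge maps are then all equivalences.

List the large vertices as $v_1,v_2,\ldots\,$, so that each comes after those
that lie between it and $u_0$. Let $T_n$ be the total space of the subtree
spanned by $u_0$, the vertices $v_1,\ldots,v_n$, and their neighbors. Each
$T_n$ is simply connected. Removing a small leaf from a tree does not change
the homotopy type of the total space. So if $u$ is the small end of
$e=e(v_n)$, then $T_n$ is equivalent to the homotopy pushout of
\[T_{n-1}\longleftarrow X_u\longrightarrow X_{v_n}\ .\]

The map $X_u\to T_{n-1}$ has a left homotopy inverse. To construct it, prune the
subtree down to $u$. Small leaves are removed by deformation retractions, and
each of the finitely many large vertices, once it has become a leaf, is removed
using the left inverse for its one remaining edge. Let $A$ be the homotopy fiber
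of the resulting map $T_{n-1}\to X_u$. It is simply connected, and
$\Omega T_{n-1}\simeq\Omega A\times\Omega X_u$. Assuming inductively that
$\Omega T_{n-1}\in\cP$, facts (W1) and (W4) show that the suspension of
$\Omega A$ is a wedge of spheres.

The left inverse $X_{v_n}\to X_u$ induces a retraction $T_n\to T_{n-1}$, which we
regard as a map of spaces over $X_u$. The homotopy fiber of a homotopy pushout of
spaces over a fixed base is the homotopy pushout of the fibers \cite{Mather}. So
$T_n\to X_u$ has fiber $A\vee F_e$, and on fibers the retraction is the collapse
$A\vee F_e\to A$. By (W3), the homotopy fiber of $T_n\to T_{n-1}$ is
\[W_{v_n}=F_e\vee(F_e\wedge\Omega A)\ ,\]
which is a wedge of spheres. Multiplication of loops gives an equivalence
$\Omega T_{n-1}\times\Omega W_{v_n}\to\Omega T_n$, and by (W2),
$\Omega T_n\in\cP$. This completes the induction.

If we use Moore loops, these equivalences extend one another. Since $T$ is the
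union of the $T_n$, they combine to a weak equivalence from the weak product to
$\Omega T$.
\end{proof}

\section{Systems of three spheres}
\label{sec:three}

In this section we prove Theorem~C. Let $M$ be one of the manifolds named
there.

The dual graph of a system has one vertex for each piece and one edge for each
sphere. A piece that is a punctured $3$-sphere has valence at least $3$, because
no sphere of the system bounds a ball and no two are parallel. If
$M=P_1\#P_2\#P_3$, the dual graph is a tree with one vertex for each $P_i$. It is
therefore either a \emph{path} with two edges, or a \emph{tripod} whose center is
a punctured $3$-sphere. If $M=(S^1\times S^2)\#(S^1\times S^2)$, the dual graph
has rank $2$, so it is a \emph{rose} with two edges, or a \emph{theta} or a
\emph{barbell} with three. Thus every system has two or three spheres. A tripod
system contains three path systems, one with each $P_j$ in the middle. A theta
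system contains three rose systems, and a barbell system contains one.

For a system $\Sigma$, let $H(\Sigma)$ be the group of orientation-preserving
diffeomorphisms of $M$ that preserve each sphere of $\Sigma$ and each of its
sides.

\begin{lemma}
\label{lem:small}
If $\Sigma$ is a tripod or theta system, and $X$ is the universal cover of
$BH(\Sigma)$, then $\Omega X\in\cP$.
\end{lemma}

\begin{proof}
Let $C_3$ be the $3$-sphere with three open balls removed. The space of ordered
triples of distinct points in $S^3$ is equivalent to the $\SO(4)$-orbit of a
triple on a great circle. By \eqref{eq:balls} and Hatcher's theorem, $\D(C_3)$
is therefore equivalent to the group $\SO(2)$ of rotations about that circle.
Lemma~\ref{lem:cutting} gives, in the two cases, fibrations
\begin{align*}
Y(P_1)\times Y(P_2)\times Y(P_3)&\longrightarrow BH(\Sigma)
   \longrightarrow B\!\SO(2)\ ,\\
\SO(3)^3&\longrightarrow BH(\Sigma)\longrightarrow B\!\SO(2)^2\ .
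\end{align*}
For the second one we take $R$ to be three copies of $S^2\times I$. In each case
the universal cover of the fiber is a product of copies of $S^2$ and $S^3$, by
lemma~\ref{lem:Y}. It follows that $\pi_2(X)$ is free abelian of some finite rank
$a$, and that the $2$-connected cover of $X$ is that of the fiber, which is a
product $(S^3)^c$. Multiplying $a$ loops that form a basis of $\pi_1(\Omega X)$
with the map from the loop space of this cover gives an equivalence
$(S^1)^a\times(\Omega S^3)^c\to\Omega X$.
\end{proof}

\begin{lemma}
\label{lem:is a tree}
The space $B\!\diff(M)$ is equivalent to the total space of a countable tree of
simply connected spaces, with the following description.
\begin{enumerate}
\item The small vertices are the isotopy classes of systems of three spheres,
and the large vertices are the isotopy classes of systems of two spheres.
\item The space at the class of $\Sigma$ is the universal cover of $BH(\Sigma)$.
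\item The edge maps are induced by inclusions $\Sigma'\subset\Sigma$, and they
are maps of the kind considered in proposition~\ref{prop:adding}(2).
\item Each large vertex has at least two neighbors that are tripod or theta
systems.
\end{enumerate}
\end{lemma}

\begin{proof}
The poset of systems has only two levels. Its realization is therefore equivalent
to the double mapping cylinder of the two projections from the space of pairs
$\Sigma'\subset\Sigma$, where $\Sigma'$ has two spheres and $\Sigma$ has three. By
theorem~\ref{thm:BBS}, the Borel construction for the action of $\diff(M)$ on this
cylinder is $B\!\diff(M)$. This expresses $B\!\diff(M)$ as a connected graph of
connected spaces, with the vertices listed in (1). The graph is countable because
the space of systems is separable and locally connected.

By isotopy extension, the space at the class of $\Sigma$ is the classifying space
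of the stabilizer of $\Sigma$ in $\diff(M)$. An element of this stabilizer acts
trivially on the dual graph. For a sum of three irreducibles this is because it
preserves the conjugacy class of each $\pi_1(P_i)$. In the other case it is because
it acts trivially on the first homology of the graph. So the stabilizer is a union
of components of $H(\Sigma)$, and the vertex space is a covering space of
$BH(\Sigma)$. For the same reason, each edge space maps homeomorphically to the
space at its small vertex.

Consider an inclusion $\Sigma'\subset\Sigma$. If $\Sigma'$ is a path system, let $C$
be its middle piece. If it is a rose system, let $C$ be the complement of an open
collar of $\Sigma'$. The third sphere of $\Sigma$ lies in $C$, and up to homotopy
$H(\Sigma)\subset H(\Sigma')$ is the inclusion $H\subset H'$ of
section~\ref{sec:adding}, in case (i) or case (ii) respectively. By
proposition~\ref{prop:adding}(1), all the edge maps are injective on fundamental
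groups. The fundamental group of such a graph of spaces contains the group of each
vertex, and maps onto the fundamental group of the graph \cite{Serre}. Since
$B\!\diff(M)$ is simply connected, the graph is a tree and every vertex space is
simply connected. This proves (1), (2) and (3).

In particular, the stabilizer of $\Sigma'$ in $\diff(M)$ is the identity component
of $H(\Sigma')$. So the edges at its vertex correspond to the isotopy classes in $C$
of the third sphere. For a path system there are at least two of these, since
$\pi_0(H)\to\pi_0(H')$ is not surjective. For a rose system, two of the three ways
to divide the boundary spheres of $C$ into pairs give theta systems. This proves
(4).
\end{proof}

\begin{proof}[Proof of Theorem~C]
Apply proposition~\ref{prop:tree} to the tree of lemma~\ref{lem:is a tree}, taking
for $u_0$ a tripod or theta system $\Sigma$. Its hypotheses hold by
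proposition~\ref{prop:adding}(2) and lemma~\ref{lem:small}, and
$\Omega T\simeq\diff(M)$.

Suppose that $M\neq\RP^3\#\RP^3\#\RP^3$. Call a large vertex \emph{active} if it is a
rose system, or a path system whose middle summand is not $\RP^3$. Each tripod or
theta vertex has three neighbors, and at least one of them is active. By
lemma~\ref{lem:is a tree}(4), there is a ray in the tree whose small vertices are all
tripods or thetas. Every second one of these contributes a different active vertex, so
there are infinitely many active vertices. For each active $v$,
proposition~\ref{prop:adding}(3) shows that $W_v$ contains a sphere of every dimension
$\geq2$. By (W2), $\diff(M)$ is a weak product in $\cP$ in which every $\Omega S^m$
occurs infinitely often. Lemma~\ref{lem:absorb} now gives $\diff(M)\simeq\U$.

Suppose that $M=\RP^3\#\RP^3\#\RP^3$. Then every $F_e$ is contractible, so
$X_{u_0}\to T$ is an equivalence. That is, the identity component of $H(\Sigma)$ is
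equivalent to $\diff(M)$. Since $Y(\RP^3)$ is contractible, the restriction
$H(\Sigma)\to\D(C_3)\simeq\SO(2)$ is a homotopy equivalence. Remove from $S^3$ three
round balls centered on a great circle. Rotation about this circle extends over the
three punctured copies of $\RP^3$, and so defines a circle action on $M$. The inclusion
of this circle in $\diff(M)$ is a homotopy equivalence.
\end{proof}

\section{The remaining cases}
\label{sec:rest}

\begin{proof}[Proof of Theorem~B]
If $M$ is a sum of three elliptic manifolds, Theorem~C applies. If it has three summands
and one of them has infinite fundamental group, let $N$ be that summand. If it has four or
more, let $N$ be the sum of all but two of them. In these cases, and in the case
$M=N\#S^1\times S^2$, proposition~\ref{prop:sliding} shows that $\U$ is a homotopy retract
of $\diff(M)$. By the last remark of section~\ref{sec:wedges}, it is a direct factor.
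\end{proof}

\begin{proof}[Proof of Theorem~A]
A compact Lie group is a finite complex, so (1) implies (2). Browder \cite{Browder} proved
that $\pi_2$ vanishes for a connected H-space whose integral homology is finitely
generated, so (2) implies (3).

Assume (3), and suppose that $M$ is reducible. By lemma~\ref{lem:rotating}, all its
summands are irreducible. Since $\pi_2(\U)\neq0$, Theorem~B shows that $M$ has two
summands or is $\RP^3\#\RP^3\#\RP^3$. If it has two, proposition~\ref{prop:two} puts it in
the list. So (3) implies (4).

Finally, (4) implies (1) by theorem~\ref{thm:irreducible}, proposition~\ref{prop:two}, and
the last paragraph of section~\ref{sec:three}.
\end{proof}

\begin{proof}[Proof of the corollaries]
By (W2), the group displayed in the first corollary is $\pi_k(\U)$. The terms with $m=k+1$
give it infinite rank. The homotopy groups of $\Diff(M)$ are countable, so each has
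countably infinite rank. A connected H-space is rationally a weak product of
Eilenberg--Mac\,Lane spaces, so these ranks determine its rational homotopy type.

For $M$ as in Theorem~C, the tree of lemma~\ref{lem:is a tree} is infinite. Two systems are
carried to one another by a diffeomorphism when their dual graphs, labeled by the oriented
summands, are isomorphic. So $\pi_0(\Diff(M))$ acts on the tree with finitely many orbits of
vertices, and is countably infinite. Thus $\Diff(M)$ is homotopy equivalent to $\Z\times\U$,
or in the exceptional case to $\Z\times S^1$. By the theorem of Henderson and Schori
\cite[Theorem~IX.7.3]{BP}, homotopy equivalent separable manifolds modeled on $\R^\infty$ are
homeomorphic.
\end{proof}

For the manifolds of Theorem~B with three or more summands that Theorem~C does not cover, the
poset of systems has more than two levels, and proposition~\ref{prop:tree} does not apply. We
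do not know whether $\diff(M)\simeq\U$ for them. An Eilenberg swindle shows that this depends
only on the suspension.

\begin{proposition}
Let $M$ be as in Theorem~B. Then $\diff(M)\simeq\U$ if and only if the suspension of
$\diff(M)$ is homotopy equivalent to a wedge of spheres.
\end{proposition}

\begin{proof}
One direction is (W1). For the other, put $G=\diff(M)$, and suppose that its suspension is a
wedge of spheres $W$. As a topological group, $G$ is a homotopy retract of $\Omega W$, and hence
a direct factor of it. By (W2) and lemma~\ref{lem:absorb}, $\U\simeq\U\times\Omega W$, so
$\U\simeq G\times F'$ for some $F'$. Also $\U$ is equivalent to the weak product of infinitely
many copies of itself. Splitting one $G$ off this product gives $\U\simeq G\times\U$. On the
other hand, Theorem~B gives
\[G\simeq\U\times F\simeq\U\times\U\times F\simeq\U\times G\ .\]
Therefore $G\simeq\U$.
\end{proof}

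\end{document}
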